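\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[allcolors=blue,colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\il}{\Delta_{\infty}}
\newcommand{\ilN}{\Delta_{\infty}^N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Om}{\Omega}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\cF}{\mathcal F}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Second order regularity for the infinity Laplace equation]{Second order Sobolev regularity for the infinity Laplace equation in three dimensions}
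\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider viscosity solutions to the infinity Laplace equation
$$ \la Du,D^2uDu\ra=0 $$
in a domain of $\R^3$, and prove that $|Du|^\alpha\in W^{1,2}_\loc$ for every $\alpha\geq\frac12$. Regularity of this kind was known in the plane by a theorem of Koch, Zhang and Zhou. The same estimate holds for $p$-harmonic functions, with a constant independent of $p>2$. The proof combines the Gauss--Bonnet theorem with hidden divergence structures that cancel all second derivatives tangential to the level surfaces. It follows that the equation holds almost everywhere in the form $\la Du,D|Du|^2\ra=0$.
\end{abstract}
\maketitle
\tableofcontents

%--------------------------------------------------------------------
\section{Introduction}
%--------------------------------------------------------------------
Second order estimates based on pointwise identities have been obtained for the planar infinity Laplacian by Koch, Zhang and Zhou \cite{kzz}, and for equations of $p$-Laplace type by Dong, Peng, Zhang and Zhou \cite{dpzz}, Sarsa \cite{sarsa}, and Feng, Parviainen and Sarsa \cite{fps}. The subject of this article is the infinity Laplace equation
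\begin{equation}\label{eq:inf}
 \il u:=\sum_{i,j=1}^n u_{x_i}u_{x_j}u_{x_ix_j}=0,
\end{equation}
introduced by Aronsson \cite{aronsson67} to describe optimal Lipschitz extensions. Its viscosity solutions, the infinity harmonic functions, need not belong to $W^{2,2}_\loc$. However, formally $\il u=\frac12\la Du,D|Du|^2\ra$, so the second derivatives enter the equation only through $D|Du|$. For $n=2$, it is shown in \cite{kzz} that $D|Du|$ exists and belongs to $L^2_\loc$. That proof rests on a planar identity for $\det D^2u$, and to our knowledge the corresponding question has been open in every higher dimension. Our aim is to answer it for $n=3$.

We start from an idea of Feng, Parviainen and Sarsa \cite{fps}. In their work on the general parabolic $p$-Laplace equation, they collect expressions that have a hidden divergence structure, and add them with weights chosen so that the harmful terms cancel and a positive definite quadratic form remains. In $\R^3$, one of their structures takes the form
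\begin{equation}\label{eq:intro}
 Q=\diverg\Big(\frac{D^2uDu-\Delta uDu}{|Du|}\Big)+2|Du|K.
\end{equation}
Here $K$ is the Gauss curvature of the level surfaces of $u$, and $Q$ is a quadratic form in $D^2u$. For solutions to the regularized $p$-Laplace equation with $p>2$, we have $Q\geq|D|Du||^2/|Du|$. The last term of \eqref{eq:intro} is absent in the plane. In three dimensions, it can be integrated by the coarea formula and the Gauss--Bonnet theorem, as in the work of Stern \cite{stern}.

The first difficulty is that localizing this argument produces terms containing the tangential second derivatives of $u$. For a fixed $p$ they can be absorbed, but as $p\to\infty$ only $D|Du|$ remains under control. We remove these terms with a further divergence structure, Lemma \ref{lem:div3}, whose weights depend on the direction of the gradient.

The second difficulty is topological. We have no bound, uniform in $p$, for the number of curves in which a level surface meets the boundary of a box. We therefore count these curves with signs. The signs are taken from a family of nested cubes that records the approximate direction of $Du$. The size of this family can be estimated by a power less than one of the integral that we want to bound. This leads to the following result, in which $\infty$-harmonic means infinity harmonic.

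\begin{theorem}\label{thm:main}
Let $\Om\subset\R^3$ be a domain and $2<p\leq\infty$. If $u\colon\Om\to\R$ is $p$-harmonic, then $|Du|^\alpha\in W^{1,2}_\loc(\Om)$ for every $\alpha\geq\frac12$, and
\begin{equation}\label{eq:main}
 \int_{B_r}\big|D|Du|^\alpha\big|^2dx\leq\frac{C}{r^2}\int_{B_{2r}}|Du|^{2\alpha}dx
\end{equation}
for all concentric balls $B_r\subset B_{2r}\Subset\Om$. The constant $C$ depends only on $\alpha$. In particular, every infinity harmonic function in $\Om$ satisfies $|Du|\in W^{1,2}_\loc(\Om)$.
\end{theorem}

Thus equation \eqref{eq:inf} acquires a pointwise meaning.

\begin{corollary}[Pointwise equation]\label{cor:pointwise}
Let $u$ be infinity harmonic in a domain $\Om\subset\R^3$. Then, for every $\alpha\geq\frac12$,
$$ \la Du,D|Du|^\alpha\ra=0\quad\text{almost everywhere in }\Om. $$
\end{corollary}

For $p=\infty$, one cannot replace $|Du|$ by $Du$, nor $W^{1,2}_\loc$ by $W^{1,3}_\loc$; see Example \ref{ex:aronsson}. The planar theorem of \cite{kzz} allows all $\alpha>0$. We do not know whether this is so in $\R^3$, and our method does not apply when $n\geq4$.

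Let us place these results among the earlier ones. Infinity harmonic functions are limits of $p$-harmonic functions by the work of Bhattacharya, DiBenedetto and Manfredi \cite{bdm} and the uniqueness theorem of Jensen \cite{jensen}. Crandall, Evans and Gariepy \cite{ceg} characterized them by comparison with cones. In the plane, Savin \cite{savin} proved $C^1$-regularity, and Evans and Savin \cite{evanssavin} proved H\"older continuity of the gradient. Evans and Smart \cite{es} established everywhere differentiability in all dimensions, and their flatness estimate is an important tool below. A recent preprint \cite{openai} obtains H\"older continuity of the gradient for all $n\geq3$, with a nonexplicit exponent. That result does not give weak differentiability of $|Du|$, and we do not use it.

For finite $p$, Manfredi and Weitsman \cite{mw} proved that $p$-harmonic functions belong to $W^{2,2}_\loc$ when $1<p<3+\frac2{n-2}$. By \cite{dpzz,sarsa}, one has $|Du|^{\alpha-1}Du\in W^{1,2}_\loc$ whenever
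$$ 2\alpha>\frac{(p-1)(n-2)}{n-1}, $$
and Kim \cite{kim} has recently lowered this threshold. For $n\geq3$, the displayed condition admits no exponent in the limit $p\to\infty$. The closest result in three dimensions is due to Jin, who proved local integrability of $|D^2u|^2/|Du|$ for $5\leq p<\infty$ by the Gauss--Bonnet theorem, Fenchel's inequality and the coarea formula. We know this work through \cite[Section 5]{sharp}, where the weight is improved further. Such estimates involve the whole Hessian, so by Example \ref{ex:aronsson} their constants cannot stay bounded as $p\to\infty$. For finite $p$, what is new in Theorem \ref{thm:main} is the uniformity of the constant. The use of the maximum principle to restrict the topology of level surfaces also appears in the work of Bray, Kazaras, Khuri and Stern \cite{bkks} on the positive mass theorem.

Section \ref{sec:prel} contains the notation and the results that we quote, and Section \ref{sec:plan} outlines the argument. The divergence structures and the auxiliary lemmas are given in Section \ref{sec:tools}. In Section \ref{sec:curv} we estimate the curvature term. Theorem \ref{thm:main} and Corollary \ref{cor:pointwise} are proved in Section \ref{sec:final}. The auxiliary lemmas are proved in the appendices.

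%--------------------------------------------------------------------
\section{Preliminaries}\label{sec:prel}
%--------------------------------------------------------------------
From now on $n=3$, and $e_1,e_2,e_3$ is the standard basis. We write $B_r(x)$ for an open ball, $(g)_B$ for the mean value of $g$ over $B$, and
$$ U_a:=[-a,a]^3. $$
Dyadic cubes are half-open, so that any two are nested or disjoint. The side length of a cube $P$ is $\ell(P)$. Unless a dependence is indicated, $C$ denotes an absolute constant that may change from line to line.

For a smooth function $u$ and vectors $\xi,\tau$, we put $u_{\xi\tau}:=\la \xi,D^2u\,\tau\ra$ and
$$ \rho:=|Du|,\qquad f:=|Du|^{1/2}. $$
Where $\rho>0$, we set $\nu:=Du/\rho$, so that $D\rho=D^2u\,\nu$. As in \cite{fps}, we write
$$ \ilN u:=u_{\nu\nu},\qquad \Delta_Tu:=\Delta u-\ilN u,\qquad D_T\rho:=D\rho-(\ilN u)\nu. $$
Let $D^2_Tu$ be the restriction of the bilinear form $D^2u$ to the plane $\nu^\perp$. The Gauss curvature of the level surface $\Sigma_t:=\{u=t\}$ is $K=\rho^{-2}\det D_T^2u$. Thus
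\begin{equation}\label{eq:decomp}
\begin{aligned}
 |D\rho|^2&=|D_T\rho|^2+(\ilN u)^2,\\
 |D^2u|^2&=|D_T^2u|^2+2|D_T\rho|^2+(\ilN u)^2,\\
 2\rho^2K&=(\Delta_Tu)^2-|D_T^2u|^2.
\end{aligned}
\end{equation}
Expressions defined only where $\rho>0$ are extended by zero. Recall that $D^2u$ and $D\rho$ vanish almost everywhere on $\{\rho=0\}$.

\begin{definition}
A continuous function $u$ is \emph{infinity harmonic} if $\il\varphi(x)\geq0$ whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $x$, and $\il\varphi(x)\leq0$ whenever $u-\varphi$ has a local minimum at $x$. For $p<\infty$, a continuous function $u\in W^{1,p}_\loc$ is \emph{$p$-harmonic} if $\diverg(|Du|^{p-2}Du)=0$ in the weak sense.
\end{definition}

\begin{definition}
A \emph{regularized solution} is a $C^\infty$-function that satisfies
\begin{equation}\label{eq:reg}
 \Delta u+(p-2)\frac{\il u}{|Du|^2+\epsilon}=0
\end{equation}
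for some $2<p<\infty$ and some $0<\epsilon<\infty$.
\end{definition}

Since $\epsilon$ is arbitrary, the class of regularized solutions is preserved by translations and dilations of the variable, and by addition of constants and multiplication by nonzero constants. Its members satisfy the maximum principle.

We use the following known facts.
\begin{enumerate}
\item[(F1)] An infinity harmonic function $u$ is locally Lipschitz, and for either sign the function
$$ r\mapsto\max_{|y-x|=r}\frac{\pm(u(y)-u(x))}{r} $$
is nondecreasing as long as $B_r(x)\Subset\Om$; see \cite{ceg}. Moreover, $u$ is differentiable at every point \cite{es}.
\item[(F2)] If $u$ is infinity harmonic in $\Om$ and $B\Subset\Om$ is a ball, then the $p$-harmonic functions in $B$ with boundary values $u$ converge uniformly to $u$ as $p\to\infty$; see \cite{bdm,jensen}.
\item[(F3)] Let $2<p<\infty$. Then $p$-harmonic functions are locally Lipschitz. Given Lipschitz boundary values on a ball $B$, the minimizer of $\int_B(|Dv|^2+\epsilon)^{p/2}dx$ is a smooth solution to \eqref{eq:reg} in $B$. As $\epsilon\to0$, it converges weakly in $W^{1,p}(B)$ to the $p$-harmonic function with these boundary values; see for example \cite{lewis}.
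\item[(F4)] A continuous nonnegative weak supersolution $v$ to $\diverg(\mathcal A Dv)=0$ in $B_4$, where $\mathcal A$ is measurable, bounded and uniformly elliptic, satisfies $\int_{B_1}v\,dx\leq Cv(0)$. Here $C$ depends only on the ellipticity bounds \cite[Theorem 8.18]{gt}.
\end{enumerate}

%--------------------------------------------------------------------
\section{Plan of proof}\label{sec:plan}
%--------------------------------------------------------------------
This section is an informal guide, and the later proofs do not depend on it.

\subsection{The basic identity}
Let $u$ be a regularized solution. We integrate \eqref{eq:intro} against a cutoff function that is an average of indicator functions of boxes $R$. The task is then to bound
$$ \int_R\rho K\,dx=\int_\R\int_{\Sigma_t\cap R}K\,d\mathcal H^2dt $$
from above. Let $\bn$ be the outer normal of $R$, and let $\kappa$ be the signed curvature of the level curves on the faces. Up to corner terms, the Gauss--Bonnet theorem gives
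\begin{equation}\label{eq:planGB}
 \int_{\Sigma_t\cap R}K\,d\mathcal H^2=2\pi\chi(\Sigma_t\cap R)-\int_{\Sigma_t\cap\partial R}\la\nu,\bn\ra\kappa\,d\mathcal H^1.
\end{equation}
There are no closed components, so the Euler characteristic is at most the number of boundary curves. Fenchel's inequality would bound this number by an integral of $|\kappa|$. But $\kappa$ is proportional to $u_{\tau\tau}$, where $\tau$ is tangent to the curve, and $Q$ does not control this derivative. We must therefore keep the sign of $\kappa$.

\subsection{Formal calculation for a nearly constant direction}
Suppose that $\nu$ stays close to $\bn$ on a face. A closed level curve then bounds either a cap of the level surface or a hole in it. These contribute $1$ and $-1$ to the Euler characteristic, which is exactly $\frac1{2\pi}\int\kappa$. Hence \eqref{eq:planGB} leads to the integrand $(1-c)u_{\tau\tau}$, where $c=\la\nu,\bn\ra$.

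Following the approach of \cite{fps}, we try to match this term with a weighted sum of divergence terms. Complete $\nu,\tau$ to an orthonormal basis by $\xi$. For two weights $w_1(c)$ and $w_2(c)$, one finds
$$ \diverg\big(w_1Du+w_2\rho\,\bn\big)=w_1u_{\tau\tau}+\big(w_1+(1-c^2)w_2'\big)u_{\xi\xi}+O(|D\rho|). $$
The choice $w_1=1-c$, $w_2=-\ln(1+c)$ produces the required term and removes $u_{\xi\xi}$.

\subsection{General regularized solutions}
The weight $w_2$ is singular at $\nu=-\bn$. Near this direction we must use $-\bn$ in place of $\bn$, and every switch between the two choices costs a surface term. We have no estimate for $D\nu$ with which to control the switches.

Instead we use the fact that $u$ is almost affine near any point where $\rho$ almost attains its supremum over a ball. Consequently, $\nu$ can change substantially only if $\rho$ changes nearby. Covering the sublevel sets of $\rho$ gives a family of cubes such that all switches take place on their boundaries. The total cost is of the order $(\int Q\,dx)^{2/3}$, which can be absorbed.

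%--------------------------------------------------------------------
\section{Hidden divergence structures, the key identity and auxiliary lemmas}\label{sec:tools}
%--------------------------------------------------------------------
\subsection{Hidden divergence structures}
The three lemmas of this subsection hold for any smooth function $u$. On $\{\rho>0\}$, define
$$ X:=\frac{D^2uDu-\Delta uDu}{\rho},\qquad Q:=\frac{|D_T\rho|^2-\Delta_Tu\,\ilN u}{\rho}. $$
The first lemma is a form of \cite[Lemma 4.2]{fps}; compare also \cite{stern}.

\begin{lemma}[Hidden divergence structure 1]\label{lem:div1}
On $\{\rho>0\}$, we have
$$ Q-2\rho K=\diverg X. $$
\end{lemma}

\begin{proof}
Let $\rho_\eta:=(\rho^2+\eta)^{1/2}$ and $X_\eta:=\rho_\eta^{-1}(D^2uDu-\Delta uDu)$. The third derivatives cancel in $\diverg X_\eta$, and
\begin{equation}\label{eq:Xeta}
 \diverg X_\eta=\frac1{\rho_\eta}\Big\{|D^2u|^2-(\Delta u)^2-\frac{|D^2uDu|^2}{\rho_\eta^2}+\Delta u\frac{\il u}{\rho_\eta^2}\Big\}.
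\end{equation}
Take $\eta=0$. By \eqref{eq:decomp}, the first two terms in the braces add up to $2\rho Q-2\rho^2K$, and the last two add up to $-\rho Q$.
\end{proof}

Up to terms bounded by $|D\rho|$, the field $X$ is itself a divergence.

\begin{lemma}[Hidden divergence structure 2]\label{lem:div2}
On $\{\rho>0\}$, the components of $X$ satisfy
$$ X_k=(D\rho+D_T\rho)_k-\diverg(\nu_kDu),\qquad k=1,2,3. $$
\end{lemma}

\begin{proof}
We have $X_k=\rho_{x_k}-\nu_k\Delta u$ and $\la Du,D\nu_k\ra=\rho_{x_k}-\nu_k\ilN u=(D_T\rho)_k$.
\end{proof}

The third structure removes the tangential derivative that comes from the Gauss--Bonnet theorem. Vector fields whose divergence is controlled by $D|Du|$ are familiar from the entropy method for the planar eikonal equation \cite{dkmo}. Here one tangential derivative is retained, with a prescribed coefficient.

\begin{lemma}[Hidden divergence structure 3]\label{lem:div3}
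Let $\omega$ be a constant unit vector, and put $c:=\la\nu,\omega\ra$. At a point where $\rho>0$ and $c>-1$, let $\tau$ be a unit vector orthogonal to $\nu$ and $\omega$. Then
\begin{equation}\label{eq:div3}
\begin{aligned}
 &\diverg\big((1-c)Du-\rho\ln(1+c)\,\omega\big)\\
 &\qquad=(1-c)u_{\tau\tau}+\frac{1+c+c^2}{1+c}\ilN u-\Big(\frac{1+2c}{1+c}+\ln(1+c)\Big)\la D\rho,\omega\ra.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho_\omega=\la D\rho,\omega\ra$. Since $\rho Dc=D^2u\,\omega-cD\rho$, the left hand side equals
$$ (1-c)\Delta u-(\rho_\omega-cu_{\nu\nu})-\rho_\omega\ln(1+c)-\frac{u_{\omega\omega}-c\rho_\omega}{1+c}. $$
Choose $\xi$ so that $\nu,\xi,\tau$ are orthonormal and $\omega-c\nu=\sqrt{1-c^2}\,\xi$. Then
$$ \Delta u=u_{\nu\nu}+u_{\xi\xi}+u_{\tau\tau},\qquad u_{\omega\omega}=(1-c^2)u_{\xi\xi}+2c\rho_\omega-c^2u_{\nu\nu}. $$
On substitution, the terms containing $u_{\xi\xi}$ cancel, and \eqref{eq:div3} follows.
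\end{proof}

We shall apply the lemma to the truncated field
\begin{equation}\label{eq:Y}
 Y_\omega:=(1-c)Du-\rho\ln\big(\max\{1+c,\tfrac12\}\big)\,\omega.
\end{equation}
Both $Y_\omega$ and $\nu_kDu$ are Lipschitz, positively $1$-homogeneous functions of $Du$. They are therefore locally Lipschitz in $x$, also across the critical set of $u$. Moreover, $|Y_\omega|\leq3\rho$ everywhere, and
\begin{equation}\label{eq:Yest}
 \big|(1-c)u_{\tau\tau}-\diverg Y_\omega\big|\leq C|D\rho|\quad\text{where }\rho>0\text{ and }c>-\tfrac12.
\end{equation}

\subsection{The key identity}
Now let $u$ solve \eqref{eq:reg}. On $\{\rho>0\}$, the equation reads
\begin{equation}\label{eq:DeltaT}
 \Delta_Tu=-\Big(1+\frac{(p-2)\rho^2}{\rho^2+\epsilon}\Big)\ilN u.
\end{equation}
The mixed term of $Q$ thus becomes a square, and
\begin{equation}\label{eq:Qpos}
 Q=4|Df|^2+\frac{4(p-2)}{\rho^2+\epsilon}\la Du,Df\ra^2.
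\end{equation}

\begin{lemma}\label{lem:key}
Let $u$ be a regularized solution in $\Om$. Then $Q,\rho K\in L^1_\loc(\Om)$ and $f\in W^{1,2}_\loc(\Om)$. For every $\phi\in C_0^\infty(\Om)$,
\begin{equation}\label{eq:key}
 \int Q\phi\,dx=2\int\rho K\phi\,dx-\int\la D\rho+D_T\rho,D\phi\ra\,dx-\int\rho\la\nu,D^2\phi\,\nu\ra\,dx.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:DeltaT}, we have $2|D_T^2u|^2\geq(\Delta_Tu)^2\geq(\ilN u)^2$. Hence \eqref{eq:decomp} gives $|D\rho|^2\leq\frac23|D^2u|^2$. For $\eta>0$, it follows that
$$ \Delta\rho_\eta=\frac{|D^2u|^2+\la Du,D\Delta u\ra}{\rho_\eta}-\frac{|D^2uDu|^2}{\rho_\eta^3}\geq\frac{|D^2u|^2}{3\rho_\eta}-|D\Delta u|. $$
We test this with a nonnegative cutoff function and let $\eta\to0$, to find that $|D^2u|^2/\rho\in L^1_\loc$. Up to a constant, this function dominates $|Q|$, $\rho|K|$ and $|D\rho_\eta^{1/2}|^2$ almost everywhere, which proves the first assertions.

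By \eqref{eq:Xeta}, it also dominates $|\diverg X_\eta|$. Dominated convergence and Lemma \ref{lem:div1} therefore give
$$ \int(Q-2\rho K)\phi\,dx=-\int\la X,D\phi\ra\,dx. $$
Finally, we use Lemma \ref{lem:div2} and integrate by parts.
\end{proof}

\subsection{Auxiliary lemmas}
The following lemmas are proved in the appendices. The first one is a consequence of the flatness estimate of Evans and Smart \cite{es}, adapted to equation \eqref{eq:reg}.

\begin{lemma}\label{lem:ES}
Let $u_j$ be regularized solutions in a ball $B$, with uniformly bounded gradients, and suppose that $u_j\to u$ uniformly. If $u$ is differentiable at $x\in B$, then
$$ \limsup_{j\to\infty}\,\la Du_j(x),Du_j(x)-Du(x)\ra\leq0. $$
\end{lemma}

The second one says that a solution is almost affine near a point where the length of its gradient is almost maximal.

\begin{lemma}\label{lem:flat}
For every $0<\sigma<\frac12$ there is $\delta=\delta(\sigma)\in(0,\sigma]$ with the following property. If $u$ is a regularized solution in $B_{r/\delta}(x)$ and
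$$ \rho(x)\geq(1-\delta)\sup_{B_{r/\delta}(x)}\rho, $$
then
$$ |u(y)-u(x)-\la Du(x),y-x\ra|\leq\sigma\rho(x)|y-x|\quad\text{whenever }|y-x|\leq r. $$
\end{lemma}

The third one is a local maximum estimate for $f=|Du|^{1/2}$.

\begin{lemma}\label{lem:max}
Let $0<\beta<1$ and $h\geq0$. If $u$ is a regularized solution in a neighborhood of $\overline{B_r}$, then
$$ \sup_{B_{r/2}}f\leq\max\Big\{(1+\beta)h,\ C(\beta)\big((f-h)_+\big)_{B_r}\Big\}. $$
\end{lemma}

The choice $h=0$, together with the Cauchy--Schwarz inequality, gives
\begin{equation}\label{eq:sup}
 \sup_{B_{r/2}}\rho\leq C(\rho)_{B_r}.
\end{equation}
None of these constants depends on $p$ or $\epsilon$.

%--------------------------------------------------------------------
\section{Estimate for the curvature term}\label{sec:curv}
%--------------------------------------------------------------------
Throughout this section, $u$ is a regularized solution in a neighborhood of $U_2$, and $\rho\leq1$ in $U_2$. We fix $1\leq a<b\leq2$ and put
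$$ d:=b-a,\qquad U:=U_{a+d/2},\qquad E:=\int_{U_b}|Df|^2dx. $$
Let $\zeta$ be a smooth even function, compactly supported in $(-a-\frac d2,a+\frac d2)$, equal to one on $[-a,a]$ and nonincreasing on $[0,\infty)$. We choose it so that $|\zeta'|\leq C/d$ and $|\zeta''|\leq C/d^2$. Our cutoff function is
\begin{equation}\label{eq:phi}
 \phi(x):=\zeta(x_1)\zeta(x_2)\zeta(x_3).
\end{equation}
Since $|D\rho|\leq2|Df|$ almost everywhere in $U_2$, we have
\begin{equation}\label{eq:lower}
 \int\big(|D\rho||D\phi|+\rho|D^2\phi|\big)dx\leq C\big(d^{-1}E^{1/2}+d^{-2}\big).
\end{equation}

\begin{proposition}\label{prop:curv}
Under the above assumptions,
$$ \int\rho K\phi\,dx\leq C\big(d^{-2}+d^{-1}E^{1/2}+d^{-1}E^{2/3}\big). $$
\end{proposition}

The proof is given at the end of the section. It rests on Lemma \ref{lem:cubes}, which constructs the family of cubes, and Lemma \ref{lem:GB}, which estimates the total curvature of one level surface.

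\subsection{A family of cubes}

\begin{lemma}\label{lem:cubes}
There is a family $\cF$ of dyadic cubes in $U_b$, of side length at most one, with the following properties.
\begin{enumerate}
\item[(i)] For each $\lambda>0$, only finitely many $P\in\cF$ satisfy $\sup_P\rho>\lambda$. Every $x\in U$ with $\rho(x)>0$ belongs to a cube of $\cF$, and hence to a smallest one, denoted by $P(x)$.
\item[(ii)] If $x\in U$, $\rho(x)>0$ and $|y-x|\leq4\ell(P(x))$, then
$$ |u(y)-u(x)-\la Du(x),y-x\ra|\leq\tfrac1{60}\rho(x)|y-x|. $$
\item[(iii)] If $x,y\in U\cap\{\rho>0\}$ and $P(x)=P(y)$, then $|\nu(x)-\nu(y)|\leq\frac1{10}$.
\item[(iv)] We have
$$ \Lambda:=\sum_{P\in\cF}\ell(P)^2\sup_P\rho\leq C\big(d^{-1}+E^{2/3}\big). $$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\delta(\frac1{60})$ be given by Lemma \ref{lem:flat}, and put $q:=(1-\delta)^{1/4}$. For $j\geq0$, consider the compact set
$$ G_j:=\{x\in U:f(x)\leq q^j\}. $$
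Note that $G_0=U$. We first cover each $G_j$, by the telescoping argument that is commonly used to compare capacity and Hausdorff content; see for example \cite{hk}.

Fix $j$ and let $g:=(f-q^j)_+$. For $x\in G_j$ and $i\geq0$, put
$$ r_i:=2^{-i-1}d,\qquad g_i:=(g)_{B_{r_i}(x)}. $$
These balls lie in $U_b$, and $g_i\to g(x)=0$. Lemma \ref{lem:max}, with $1+\beta=1/q$, provides an absolute constant $\eta>0$ such that
\begin{equation}\label{eq:small}
 g_i\leq\eta q^j\quad\Longrightarrow\quad f\leq q^{j-1}\ \text{ in }B_{r_i/2}(x).
\end{equation}
If $g_0\leq\eta q^j$, we set $i(x):=0$. Otherwise, let $i_0$ be the largest index with $g_{i_0}>\eta q^j$. By the Poincar\'e inequality,
$$ \eta q^j<\sum_{i\geq i_0}|g_i-g_{i+1}|\leq C\sum_{i\geq i_0}r_i^{1/4}\Big(r_i^{-3/2}\int_{B_{r_i}(x)}|Df|^2dy\Big)^{1/2}. $$
Since $\sum_ir_i^{1/4}\leq C$, there is an index $i=i(x)\geq i_0$ such that
\begin{equation}\label{eq:heavy}
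 q^{2j}r_i^{3/2}\leq C\int_{B_{r_i}(x)}|Df|^2dy.
\end{equation}
For this index, $g_{i+1}\leq\eta q^j$. In both cases, \eqref{eq:small} shows that $f\leq q^{j-1}$ in $B_{r_{i(x)}/4}(x)$.

Let $\ell_i$ be the largest integer power of two not exceeding $\delta r_i/24$. For every $x\in G_j$, take the dyadic cubes of side $\ell_{i(x)}$ whose closures contain $x$. Their union is a neighborhood of $x$. By compactness, finitely many of all these cubes cover $G_j$. Keeping the maximal ones among them, we obtain a finite disjoint family $\cF_j$ that covers $G_j$. By the choice of $\ell_i$,
\begin{equation}\label{eq:upper}
 \rho\leq q^{2j-2}\ \text{ in }B_{4\ell(P)/\delta}(z)\subset U_b\qquad\text{for all }z\in P\in\cF_j.
\end{equation}

Let $m_i$ be the number of cubes of side $\ell_i$ in $\cF_j$. Comparing volumes gives $m_i\leq Cr_i^{-3}$. If $i\geq1$, then the closure of each such cube contains a point $x$ satisfying \eqref{eq:heavy}. Choose one such point for each cube. The corresponding balls $B_{r_i}(x)$ have bounded overlap, because $r_i\leq C\ell_i$. Hence
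$$ m_i\leq C\Gamma r_i^{-3/2}\quad\text{for }i\geq1,\qquad\text{where }\Gamma:=q^{-2j}E. $$
We split the following sum according to whether $\Gamma r_i^{3/2}\geq1$ or not, and obtain
\begin{equation}\label{eq:content}
 \sum_{P\in\cF_j}\ell(P)^2\leq\frac Cd+C\sum_{i\geq1}\min\big\{r_i^{-1},\Gamma r_i^{1/2}\big\}\leq C\big(d^{-1}+q^{-4j/3}E^{2/3}\big).
\end{equation}

Let $\cF$ consist of those cubes $P\in\cF_j$, $j\geq0$, that are not contained in any cube of a family $\cF_{j'}$ with $j'>j$. By \eqref{eq:upper} and \eqref{eq:content},
$$ \Lambda\leq C\sum_{j\geq0}\big(q^{2j}d^{-1}+q^{2j/3}E^{2/3}\big), $$
which proves (iv). The finiteness assertion of (i) also follows from \eqref{eq:upper}.

Now let $x\in U$ and $\rho(x)>0$. Since $\cF_0$ covers $U$ and \eqref{eq:upper} holds, there is a largest $j$ such that $x$ belongs to a cube $P\in\cF_j$. This cube belongs to $\cF$. Any other cube of $\cF$ containing $x$ comes from a family with a smaller index, so it is not contained in $P$ and must contain $P$. Thus (i) holds with $P(x)=P$. By the maximality of $j$, we have $x\notin G_{j+1}$, that is,
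$$ \rho(x)>q^{2j+2}=(1-\delta)q^{2j-2}. $$
In view of \eqref{eq:upper}, Lemma \ref{lem:flat} gives (ii).

Finally, suppose that $P(x)=P(y)$ has side $\ell$, and let $v$ be a unit vector. The points $x\pm2\ell v$ lie within distance $4\ell$ of $y$. We compute the difference $u(x+2\ell v)-u(x-2\ell v)$ by (ii), once at $x$ and once at $y$. This gives
$$ |\la Du(x)-Du(y),v\ra|\leq\tfrac1{60}\big(\rho(x)+2\rho(y)\big)\leq\tfrac1{20}\max\{\rho(x),\rho(y)\}. $$
Since $|\nu(x)-\nu(y)|\leq2|Du(x)-Du(y)|/\max\{\rho(x),\rho(y)\}$, we obtain (iii).
\end{proof}

Functions that depend only on $P(x)$ have a simple expansion. Given numbers $\theta_P\in[-1,1]$, $P\in\cF$, let $c_P:=\theta_P-\theta_{\widehat P}$, where $\widehat P$ is the smallest cube of $\cF$ strictly containing $P$. If there is no such cube, let $c_P:=\theta_P$. Then
\begin{equation}\label{eq:telescope}
 |c_P|\leq2,\qquad\sum_{P'\in\cF,\,P'\supset P}c_{P'}=\theta_P,\qquad\theta_{P(x)}=\sum_{P\in\cF}c_P\one_P(x)
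\end{equation}
for $x\in U\cap\{\rho>0\}$. We shall need the following consequence. If $Z$ is a Lipschitz vector field supported in $U$, with $|Z|\leq M\rho$, then
\begin{equation}\label{eq:parts}
 \Big|\int_{U\cap\{\rho>0\}}\theta_{P(x)}\diverg Z\,dx\Big|\leq12M\Lambda.
\end{equation}
Indeed, restrict the last sum in \eqref{eq:telescope} to the finitely many cubes with $\sup_P\rho>\lambda$. With each cube, this subfamily contains all cubes of $\cF$ that contain it, so the restricted sum is bounded by one in absolute value. By the divergence theorem in each cube, its integral against $\diverg Z$ is at most $12M\Lambda$ in absolute value. Since $\diverg Z=0$ almost everywhere on $\{\rho=0\}$, dominated convergence gives \eqref{eq:parts} as $\lambda\to0$.

We can now define the signs. By Lemma \ref{lem:cubes}(iii), for $k=1,2,3$ there is a function $F_k\colon U\cap\{\rho>0\}\to\{-1,1\}$, depending only on $P(x)$, such that
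\begin{equation}\label{eq:signs}
 F_k\nu_k\geq-\tfrac1{10}.
\end{equation}
To obtain it, choose the sign attached to $P$ so that $F_k\nu_k\geq0$ at one point $x$ with $P(x)=P$. If there is no such point, choose it arbitrarily.

\subsection{The Gauss--Bonnet theorem in a box}
Let $s_1,s_2,s_3\in(a,a+\frac d2)$ be numbers that are not dyadic rationals, and let
$$ R=R_s:=[-s_1,s_1]\times[-s_2,s_2]\times[-s_3,s_3]\subset U. $$
If $S$ is a closed face of $R$ and $P\in\cF$, then $P\cap S$ is empty or a rectangle. We denote its boundary in the plane of $S$ by $\partial(P\cap S)$. On the face with outer normal $\bn=\pm e_k$, we put $F:=\pm F_k$. Thus $F\la\nu,\bn\ra\geq-\frac1{10}$.

We call $t$ \emph{regular} if it is a regular value of $u$ on $R$, and of the restrictions of $u$ to the faces and edges of $R$ and to the sides of all the rectangles $P\cap S$, and if it is not attained at any of their vertices. By Sard's theorem, almost every $t$ is regular. For such $t$, the set $\Sigma_t\cap R$ is a compact orientable surface with corners, whose boundary is $\Sigma_t\cap\partial R$. By Lemma \ref{lem:cubes}(i), it meets the closures of only finitely many cubes of $\cF$. Therefore
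$$ N(t):=\sum_S\sum_{P\in\cF}\#\big(\Sigma_t\cap\partial(P\cap S)\big) $$
is finite. Every point of $\Sigma_t$ on an edge of $R$ is counted in $N(t)$.

On a face, let $D'u$ be the component of $Du$ parallel to the face, and put $\bm:=D'u/|D'u|$. Let $\tau$ be a unit tangent of the level curve. The curvature vector of this curve is $\kappa\bm$, where
\begin{equation}\label{eq:kappa}
 \kappa=-\frac{u_{\tau\tau}}{|D'u|}.
\end{equation}
If a closed level curve lies in one face, then the integral of $\kappa$ over it is $2\pi$ if $\bm$ points inwards, and $-2\pi$ if $\bm$ points outwards.

\begin{lemma}\label{lem:GB}
For every regular $t$,
$$ \int_{\Sigma_t\cap R}K\,d\mathcal H^2\leq\int_{\Sigma_t\cap\partial R}\big(F-\la\nu,\bn\ra\big)\kappa\,d\mathcal H^1+11\pi N(t). $$
\end{lemma}

\begin{proof}
Along the boundary, write $\nu=\cos\vartheta\,\bn+\sin\vartheta\,\bm$ with $0<\vartheta<\pi$. The inner conormal of the surface is $-\sin\vartheta\,\bn+\cos\vartheta\,\bm$, so the geodesic curvature is $\la\nu,\bn\ra\kappa$. There are at most $N(t)$ corners, and each exterior angle is at most $\pi$ in absolute value. By the Gauss--Bonnet theorem, it suffices to prove that
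\begin{equation}\label{eq:chi}
 2\pi\chi(\Sigma_t\cap R)\leq\int_{\Sigma_t\cap\partial R}F\kappa\,d\mathcal H^1+10\pi N(t).
\end{equation}

\emph{Step 1: The sign of a boundary curve.}
Call a component $\gamma$ of $\Sigma_t\cap\partial R$ \emph{free} if it meets none of the sets $\partial(P\cap S)$. A free curve lies in the interior of one face, and both $P(x)$ and $F(x)$ are constant along it. We define
$$ \iota(\gamma):=\frac1{2\pi}\int_\gamma F\kappa\,d\mathcal H^1\in\{-1,1\} $$
if $\gamma$ is free, and $\iota(\gamma):=1$ otherwise.

Let $\nu'$ be the component of $\nu$ parallel to the face. For every point $x$ on a free curve, there is a point $y$ on the same curve with $\bm(y)=-\bm(x)$. By Lemma \ref{lem:cubes}(iii), we have $|\nu'(x)|\leq|\nu'(x)-\nu'(y)|\leq\frac1{10}$. Together with \eqref{eq:signs}, this shows that
\begin{equation}\label{eq:free}
 |\nu'|\leq\tfrac1{10}\quad\text{and}\quad F\la\nu,\bn\ra\geq\tfrac9{10}\qquad\text{on every free curve.}
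\end{equation}

\emph{Step 2: Every component of $\Sigma_t\cap R$ has a boundary curve with $\iota=1$.}
Suppose that this fails for a component $\Sigma$. Being a connected, properly embedded surface in a topological ball, $\Sigma$ divides $R$ into two relatively open connected sets $R^+$ and $R^-$. We label them so that $\pm(u-t)>0$ in $R^\pm$ close to $\Sigma$.

All boundary curves of $\Sigma$ are free, so each bounds a closed topological disc in the interior of a face. These discs are nested or disjoint. The complement $O$ of their union in $\partial R$ is connected and does not meet $\Sigma$. Replacing $(u,t,F)$ by $(-u,-t,-F)$ does not change $\iota$, so we may assume that $O\subset R^+$.

The minimum of $u$ over the compact set $R^-\cup\Sigma$ is less than $t$. By the maximum principle, it is attained at a point $x_0\in R^-\cap\partial R$. Since $x_0\notin O$, this point lies in one of the maximal discs. Let $\gamma$ be the boundary of this disc. The points of the face just outside $\gamma$ belong to $O$, and hence $u>t$ there. Thus $\bm$ points outwards along $\gamma$. Since $\iota(\gamma)=-1$, it follows that $F=1$ on $\gamma$.

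Fix $x\in\gamma$ and put $w:=\diam\gamma$. Then $|x_0-x|\leq w\leq\sqrt2\,\ell(P(x))<2$. By Lemma \ref{lem:cubes}(ii) and \eqref{eq:free},
\begin{align*}
 u(x_0)&\geq t-\big(\tfrac1{10}+\tfrac1{60}\big)\rho(x)w,\\
 u(x-r\bn)&\leq t-\big(\tfrac9{10}-\tfrac1{60}\big)\rho(x)r\qquad\text{for }0<r\leq w.
\end{align*}
The points $x-r\bn$, $0<r\leq w$, lie in $R$, because the sides of $R$ are longer than $2$. This segment starts in $R^-$ and does not meet $\Sigma_t$, so it stays in $R^-$. But $u(x-w\bn)<u(x_0)$, contrary to the choice of $x_0$.

\emph{Step 3: Summation.}
A connected orientable surface with $m$ boundary curves has Euler characteristic at most $2-m$. By Step 2, the sum of $\iota$ over the boundary curves of such a component is at least $1-(m-1)=2-m$. There are at most $N(t)$ curves that are not free, and so
\begin{equation}\label{eq:chifree}
 2\pi\chi(\Sigma_t\cap R)\leq\sum_{\gamma\text{ free}}\int_\gamma F\kappa\,d\mathcal H^1+2\pi N(t).
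\end{equation}

Let $\gamma$ be a curve that is not free, and let $N_\gamma\geq1$ be its contribution to $N(t)$. On each face $S$, we expand $F$ by \eqref{eq:telescope}:
$$ \int_{\gamma\cap S}F\kappa\,d\mathcal H^1=\sum_{P\in\cF}c_P\int_{\gamma\cap P\cap S}\kappa\,d\mathcal H^1. $$
The rectangles that contain all of $\gamma$ in their interior, if there are any, lie in a single face and form a chain. Their coefficients telescope to $\pm1$, so together they contribute $\pm2\pi$.

Any other rectangle meets $\gamma$ in simple arcs with endpoints on its boundary. Close such an arc by a part of that boundary, and apply the theorem of turning tangents to the resulting simple closed curve. The corners of the rectangle contribute at most $2\pi$ to the turning, and so do the two junctions. Thus the integral of $\kappa$ over the arc is at most $6\pi$ in absolute value. There are $N_\gamma/2$ arcs in all, and $|c_P|\leq2$. Consequently,
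$$ \Big|\int_\gamma F\kappa\,d\mathcal H^1\Big|\leq2\pi+6\pi N_\gamma\leq8\pi N_\gamma. $$
Summing over these curves and using \eqref{eq:chifree}, we obtain \eqref{eq:chi}.
\end{proof}

It remains to average over the levels and the boxes.

\begin{proof}[Proof of Proposition \ref{prop:curv}]
Where $\rho>0$, let $\tau_k$ be a unit vector orthogonal to $\nu$ and $e_k$, and put
$$ T_k:=(F_k-\nu_k)u_{\tau_k\tau_k}. $$
This is a well defined bounded function in $U$. Indeed, $\tau_k$ is unique up to sign unless $\nu=\pm e_k$, and in that case $F_k=\nu_k$ by \eqref{eq:signs}.

We integrate the inequality of Lemma \ref{lem:GB} over $t$, and use the coarea formula in $R_s$, on its faces, and on the sides of the rectangles. Let $S_k^\pm$ be the face with outer normal $\pm e_k$. In view of \eqref{eq:kappa},
\begin{equation}\label{eq:box}
 \int_{R_s}\rho K\,dx\leq\sum_{k=1}^3\Big(\int_{S_k^-}T_k\,d\mathcal H^2-\int_{S_k^+}T_k\,d\mathcal H^2\Big)+C\sum_S\sum_{\substack{P\in\cF\\P\cap S\neq\emptyset}}\ell(P)\sup_P\rho.
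\end{equation}
Next we integrate over $s\in(a,a+\frac d2)^3$ with respect to the probability measure
$$ d\mu(s):=|\zeta'(s_1)\zeta'(s_2)\zeta'(s_3)|\,ds. $$
By \eqref{eq:phi}, we have $\int\one_{R_s}(x)\,d\mu(s)=\phi(x)$. Moreover, the set of those $s$ for which a given face meets a given cube $P$ has $\mu$-measure at most $C\ell(P)/d$. Therefore \eqref{eq:box} yields
\begin{equation}\label{eq:averaged}
 \int\rho K\phi\,dx\leq\sum_{k=1}^3\int T_k\phi_{x_k}dx+\frac{C\Lambda}d.
\end{equation}

On the set $\{F_k=\pm1\}$, take $\omega=\pm e_k$ and $c=\la\nu,\omega\ra$. There $T_k=\pm(1-c)u_{\tau_k\tau_k}$, and $c\geq-\frac1{10}$ by \eqref{eq:signs}. Hence \eqref{eq:Yest} gives
$$ \big|T_k\phi_{x_k}\mp\diverg(\phi_{x_k}Y_{\pm e_k})\big|\leq C\big(|D\rho||D\phi|+\rho|D^2\phi|\big)\quad\text{on }\{F_k=\pm1\}. $$
The indicator function of this set depends only on $P(x)$. We can thus apply \eqref{eq:parts} to $Z=\phi_{x_k}Y_{\pm e_k}$, with $M=C/d$. Using also \eqref{eq:lower}, we obtain
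$$ \Big|\int T_k\phi_{x_k}dx\Big|\leq C\big(d^{-1}\Lambda+d^{-1}E^{1/2}+d^{-2}\big). $$
The proposition now follows from \eqref{eq:averaged} and Lemma \ref{lem:cubes}(iv).
\end{proof}

%--------------------------------------------------------------------
\section{Removing the regularization}\label{sec:final}
%--------------------------------------------------------------------
\subsection{The uniform estimate}
The results above give the following bound for regularized solutions.

\begin{proposition}\label{prop:uniform}
Let $2<p<\infty$ and $\epsilon>0$, and let $u$ be a smooth solution to \eqref{eq:reg} in $\Om\subset\R^3$. Then, for all concentric balls $B_r\subset B_{2r}\Subset\Om$,
$$ \int_{B_r}\Big(|Df|^2+\frac{p-2}{|Du|^2+\epsilon}\la Du,Df\ra^2\Big)dx\leq\frac C{r^2}\int_{B_{2r}}|Du|\,dx, $$
where $f=|Du|^{1/2}$ and $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Assume first that $u$ is defined near $U_2$ and that $\rho\leq1$ in $U_2$. Put
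$$ I(a):=\int_{U_a}Q\,dx,\qquad1\leq a\leq2. $$
This is finite by Lemma \ref{lem:key}, and $Q\geq4|Df|^2$ by \eqref{eq:Qpos}. We insert the cutoff function \eqref{eq:phi} into \eqref{eq:key}. By \eqref{eq:lower}, Proposition \ref{prop:curv} and Young's inequality,
$$ I(a)\leq C\big(d^{-2}+d^{-1}I(b)^{1/2}+d^{-1}I(b)^{2/3}\big)\leq\frac1{16}I(b)+\frac C{(b-a)^3} $$
whenever $1\leq a<b\leq2$. Iterating along the sequence $a_i=2-2^{-i}$, we get
$$ I(1)\leq16^{-m}I(2)+C\sum_{i=0}^{m-1}16^{-i}8^{i+1}. $$
Letting $m\to\infty$ gives $I(1)\leq C$.

In the general case, translating and rescaling this bound yields
$$ \int_{x+U_{r/8}}Q\,dy\leq Cr\sup_{x+U_{r/4}}\rho\qquad\text{for }x\in B_r. $$
Since $x+U_{r/4}\subset B_{r/2}(x)$, estimate \eqref{eq:sup} bounds the right hand side by $Cr^{-2}\int_{B_{2r}}\rho\,dy$. We cover $B_r$ by a fixed number of such cubes and recall \eqref{eq:Qpos}.
\end{proof}

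\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a ball $B$ with $B_{2r}\Subset B\Subset\Om$. The function $u$ is Lipschitz on $\overline B$. Let $u_j$ minimize
$$ \int_B(|Dv|^2+\epsilon_j)^{p_j/2}dx $$
with boundary values $u$. Here $p_j=p$ if $p<\infty$, and $p_j\to\infty$ if $p=\infty$. By (F2) and (F3), we can choose $\epsilon_j\in(0,1]$ so small that $u_j\to u$ in $L^1(B)$.

By minimality and H\"older's inequality, $(|Du_j|)_B\leq\|Du\|_{L^\infty(B)}+1$. Hence \eqref{eq:sup} shows that the gradients $Du_j$ are locally uniformly bounded in $B$. It follows that $u_j\to u$ locally uniformly, and that $Du_j\to Du$ weakly in $L^2(B_{2r})$.

The latter convergence is in fact strong. To see this, write
$$ \int_{B_{2r}}|Du_j-Du|^2dx=\int_{B_{2r}}\la Du_j,Du_j-Du\ra\,dx-\int_{B_{2r}}\la Du,Du_j-Du\ra\,dx. $$
The last integral tends to zero. The upper limit of the first integral on the right is nonpositive, by Lemma \ref{lem:ES}, Rademacher's theorem and Fatou's lemma.

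Consequently, $f_j:=|Du_j|^{1/2}$ converges to $f:=|Du|^{1/2}$ in $L^2(B_{2r})$. By Proposition \ref{prop:uniform}, the sequence $Df_j$ is bounded in $L^2(B_r)$. Thus $f\in W^{1,2}(B_r)$, the gradients $Df_j$ converge weakly to $Df$, and
$$ \int_{B_r}|Df|^2dx\leq\liminf_{j\to\infty}\int_{B_r}|Df_j|^2dx\leq\frac C{r^2}\int_{B_{2r}}|Du|\,dx. $$
This proves the theorem for $\alpha=\frac12$.

Passing to the limit in \eqref{eq:sup} also gives $\|Du\|_{L^\infty(B_r)}\leq C(|Du|)_{B_{2r}}$. For $\alpha>\frac12$, the chain rule therefore shows that $|Du|^\alpha=f^{2\alpha}\in W^{1,2}(B_r)$, with
$$ \int_{B_r}\big|D|Du|^\alpha\big|^2dx\leq4\alpha^2\|Du\|_{L^\infty(B_r)}^{2\alpha-1}\int_{B_r}|Df|^2dx\leq C(\alpha)\,r\,\big((|Du|)_{B_{2r}}\big)^{2\alpha}. $$
Jensen's inequality now gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pointwise}]
We use the sequence from the preceding proof, with $p_j\to\infty$. Since $|Du_j|^2+\epsilon_j$ is uniformly bounded in $B_{2r}$, Proposition \ref{prop:uniform} implies that
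$$ \la Du_j,Df_j\ra\to0\quad\text{in }L^2(B_r). $$
On the other hand, $Du_j\to Du$ strongly and $Df_j\to Df$ weakly in $L^2(B_r)$. So the same products converge to $\la Du,Df\ra$ in the sense of distributions. Hence $\la Du,Df\ra=0$ almost everywhere, and the chain rule gives the claim for all $\alpha\geq\frac12$.
\end{proof}

The following known example limits what can be expected; see also \cite{kzz}.

\begin{example}[Aronsson's function]\label{ex:aronsson}
The function
$$ u(x)=|x_1|^{4/3}-|x_2|^{4/3} $$
from \cite{aronsson84} is infinity harmonic in $\R^3$. Near the point $(0,1,0)$, the derivative $u_{x_1x_1}$ is comparable to $|x_1|^{-2/3}$, whereas $|D|Du||$ is comparable to $|x_1|^{-1/3}$. Therefore $u\notin W^{2,2}_\loc$, and $|Du|^\alpha\notin W^{1,3}_\loc$ for any $\alpha>0$. By (F2), no local $L^2$-estimate for the whole Hessian of $p$-harmonic functions can be uniform as $p\to\infty$.
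\end{example}

%--------------------------------------------------------------------
\appendix
\section{Proof of Lemma \ref{lem:ES}}
%--------------------------------------------------------------------
We first prove a version of the flatness estimate of \cite{es}, by a variant of the argument given there. Let $u$ solve \eqref{eq:reg} near $\overline{B_1}=\overline{B_1(0)}$. Let $e\in\R^3$, $|e|\leq1$ and $0<\lambda\leq1$, and suppose that
$$ |Du|\leq1\quad\text{and}\quad|u(x)-\la e,x\ra|\leq\lambda\qquad\text{in }B_1. $$
We claim that
\begin{equation}\label{eq:ES}
 \la Du(0),Du(0)-e\ra\leq18\sqrt\lambda.
\end{equation}

Put $A:=(\rho^2+\epsilon)/(p-2)$ and $V:=D^2uDu$. The equation reads $A\Delta u+\il u=0$. Differentiating it gives $Lu_{x_k}=0$, where
$$ Lv:=A\Delta v+\la Du,D^2vDu\ra+\la\mathbf b,Dv\ra,\qquad\mathbf b:=2V+\frac{2\Delta u}{p-2}Du. $$
By the equation, $|\mathbf b|\leq4|V|$. Let
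$$ w:=u-\la e,x\ra,\qquad\Phi:=\la Du,Dw\ra=|Du|^2-\la e,Du\ra. $$
Then $|\Phi|\leq|Dw|\leq2$ and $Lw=\la\mathbf b,Dw\ra$. In $B_1$, we compute
\begin{align*}
 L\Phi&=2A|D^2u|^2+2|V|^2\geq2|V|^2,\\
 L(w^2)&=2A|Dw|^2+2\Phi^2+2w\la\mathbf b,Dw\ra\geq2(A+1)\Phi^2-16\lambda|V|,\\
 L(|x|^2)&=6A+2\rho^2+2\la\mathbf b,x\ra\leq6(A+1)+8|V|.
\end{align*}
Consider $v:=\Phi+w^2/\lambda-6|x|^2$. Since $v\leq-3$ on $\partial B_1$ and $v(0)\geq-2$, the maximum of $v$ is attained at an interior point. At this point,
\begin{align*}
 0\geq Lv&\geq2|V|^2-64|V|+(A+1)\big(2\Phi^2/\lambda-36\big)\\
 &\geq-512+(A+1)\big(2\Phi^2/\lambda-36\big).
\end{align*}
Hence $\Phi^2\leq274\lambda$ there. It follows that $\Phi(0)\leq\max v\leq17\sqrt\lambda+\lambda$, which proves \eqref{eq:ES}.

\begin{proof}[Proof of Lemma \ref{lem:ES}]
We may assume that $x=0$, $u(0)=0$ and $|Du_j|\leq1$. Then $e:=Du(0)$ satisfies $|e|\leq1$. Given $0<\lambda\leq1$, choose $r>0$ so small that $B_r(0)\Subset B$ and $|u(y)-\la e,y\ra|\leq\lambda r/2$ for $|y|\leq r$. For large $j$, estimate \eqref{eq:ES} applies to the function $y\mapsto u_j(ry)/r$. The upper limit in the lemma is thus at most $18\sqrt\lambda$, and $\lambda$ was arbitrary.
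\end{proof}

%--------------------------------------------------------------------
\section{Proofs of Lemmas \ref{lem:flat} and \ref{lem:max}}
%--------------------------------------------------------------------
\begin{proof}[Proof of Lemma \ref{lem:flat}]
The hypothesis persists when $r$ decreases, so it suffices to consider $|y-x|=r$. The case $\rho(x)=0$ is trivial. Suppose that the lemma fails for some $\sigma$. After normalizing and passing to a subsequence, we obtain solutions $u_j$ to \eqref{eq:reg} in $B_j(0)$, with parameters $p_j$ and $\epsilon_j$, such that
$$ u_j(0)=0,\qquad|Du_j|\leq1,\qquad Du_j(0)\to e,\qquad|e|=1. $$
They converge locally uniformly to a $1$-Lipschitz function $u$ on $\R^3$ satisfying
$$ \max_{|y|=1}|u(y)-\la e,y\ra|\geq\sigma. $$
We reach a contradiction by showing that $u(y)=\la e,y\ra$ in $B_1(0)$. Put $H_j:=(p_j-2)/(1+\epsilon_j)$. We may assume that either $H_j\to\infty$, or $H_j\leq H<\infty$ for all $j$.

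Suppose first that $H_j\to\infty$. Then $A_j\Delta u_j+\il u_j=0$ with
$$ 0<A_j=\frac{|Du_j|^2+\epsilon_j}{p_j-2}\leq\frac1{H_j}\to0. $$
By the stability of viscosity solutions, $u$ is infinity harmonic. By (F1), it is differentiable at the origin. Lemma \ref{lem:ES} gives $\la e,Du(0)\ra\geq1$, and hence $Du(0)=e$.

We now argue as Crandall and Evans do in \cite{ce}. By the monotonicity in (F1) and the Lipschitz bound, for every $r>0$ there is a point $y$ with $u(y)=|y|=r$. Then $u(sy)=sr$ for $0\leq s\leq1$, and differentiating at $s=0$ shows that $y=re$. In the same way, $u(-re)=-r$. Therefore
$$ r-|y-re|\leq u(y)\leq|y+re|-r\qquad\text{for all }y\in\R^3\text{ and }r>0. $$
Letting $r\to\infty$ gives $u(y)=\la e,y\ra$.

Suppose next that $H_j\leq H$, and write $\rho_j=|Du_j|$. The function $v_j:=1-\la e,Du_j\ra$ takes values in $[0,2]$ and solves $\diverg(\mathcal A_jDv_j)=0$, where
$$ \mathcal A_j:=\Big(\frac{\rho_j^2+\epsilon_j}{1+\epsilon_j}\Big)^{\frac{p_j-2}2}\Big(\mathrm{Id}+(p_j-2)\frac{Du_j\otimes Du_j}{\rho_j^2+\epsilon_j}\Big). $$
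Since $\rho_j\leq1$, we have $(p_j-2)\rho_j^2/(\rho_j^2+\epsilon_j)\leq H$. This quantity is also the derivative of the logarithm of the scalar factor with respect to $\ln\rho_j$. On the set $\{v_j<\frac12\}$ we have $\rho_j>\frac12$, so the eigenvalues of $\mathcal A_j$ lie in $[2^{-H},1+H]$ there.

The function $\min\{v_j,\frac12\}$ is a weak supersolution, and its gradient vanishes almost everywhere outside this set. We may thus replace $\mathcal A_j$ by the identity matrix outside the set, and apply (F4). Since $|Du_j-e|^2\leq2v_j\leq8\min\{v_j,\frac12\}$, we get
$$ \int_{B_1(0)}|Du_j-e|^2dx\leq C(H)v_j(0)\to0. $$
Again $u(y)=\la e,y\ra$ in $B_1(0)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
We may assume that $B_r=B_1(0)$ and that
$$ M:=\sup_{B_{1/2}}f>(1+\beta)h. $$
Let $\psi(x):=\min\{1-|x|,\frac12\}$, and let $y$ be a maximum point of $\psi^3f$ in $\overline{B_1}$. Then
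\begin{equation}\label{eq:pick}
 \psi(y)^3f(y)\geq M/8\qquad\text{and}\qquad f(y)\geq M.
\end{equation}
Put $\sigma:=\beta/16$, let $\delta=\delta(\sigma)$ be given by Lemma \ref{lem:flat}, and define $\theta\in(0,1)$ by $(1-\theta)^6=1-\delta$. In the ball $B_{\theta\psi(y)}(y)$, we have $\psi\geq(1-\theta)\psi(y)$, and hence $(1-\delta)\rho\leq\rho(y)$.

Lemma \ref{lem:flat} therefore applies in $B:=B_{\delta\theta\psi(y)}(y)$. Together with the divergence theorem, it gives
$$ |(Du)_B-Du(y)|\leq3\sigma\rho(y). $$
In particular, $(\rho)_B\geq(1-3\sigma)\rho(y)$. Since $f\leq(1-\sigma)^{-1}f(y)$ in $B$, it follows that $(f)_B\geq(1-4\sigma)f(y)$. As $h<f(y)/(1+\beta)$, we conclude that
$$ \big((f-h)_+\big)_B\geq\Big(1-4\sigma-\frac1{1+\beta}\Big)f(y)\geq\frac\beta4f(y). $$
Finally, by \eqref{eq:pick},
$$ M\leq8\psi(y)^3f(y)\leq C(\beta)\int_B(f-h)_+dx\leq C(\beta)\int_{B_1}(f-h)_+dx. $$
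This proves the lemma.
\end{proof}

%--------------------------------------------------------------------
\end{document}
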